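# Quasipolynomial Hitting Sets for General Noncommutative Circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic quasipolynomial-time black-box identity test for general noncommutative arithmetic circuits of polynomial degree, over every field. For $n$ variables, size $s$ and degree $d$, the hitting set has size $2^{O(\log^6(nsd))}$. Tests of this efficiency were known only for restricted models, such as branching programs and circuits with few parse trees.

The proof is a hardness-to-randomness reduction for noncommutative circuits. From a circuit that fools our test, we use the Hadamard product of a circuit with a branching program (Arvind, Joglekar and Srinivasan) to build a small circuit for the copy polynomial $\sum_w ww$. A recent lower bound rules such a circuit out.

## 1. Introduction

A *noncommutative circuit* over a field $\mathbb F$ has variables and constants at its leaves. Its other gates are sums and ordered products of two inputs. Its size is its number of gates, including leaves. It computes an element of the free algebra $\mathbb F\langle x_1,\dots,x_n\rangle$.

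*Polynomial identity testing* (PIT) asks whether this element is zero. A *hitting set* for a class of polynomials is a set of matrix tuples such that every nonzero polynomial in the class is nonzero on some tuple. An explicit hitting set gives a deterministic black-box test.

### 1.1 Previous results

Bogdanov and Wee [BW05] gave a randomized polynomial-time test for circuits of polynomial degree. Efficient derandomization has been open since then, even when the circuit is given (the white-box setting). Deterministic polynomial-time or quasipolynomial-time tests were known for restricted models.

- **Formulas and algebraic branching programs (ABPs).** Raz and Shpilka [RS05] gave a polynomial-time white-box test. Forbes and Shpilka [FS13] gave quasipolynomial hitting sets. Polynomial-size hitting sets in characteristic zero were found in 2026 [OAI26, BLM+26, Lu26].
- **Circuits with restricted parse trees.** For circuits with one parse-tree shape, and sums of a constant number of such circuits, there are polynomial-time white-box tests [LMP19, LLS19] and quasipolynomial hitting sets [ST18].

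For general circuits of polynomial degree, the best route we know of is to reduce to commutative PIT and use the Kabanets–Impagliazzo generator [KI04]. The superpolynomial commutative lower bounds of November 2026 reach $m^{\Omega(\log m/(\log\log m)^2)}$ for $m$-variate polynomials (see [Raz26, §1]). With hardness of this strength, the generator needs $2^{\Omega(\sqrt{\log s})}$ seed variables. This route can give subexponential time, but not quasipolynomial time.

Exponential *noncommutative* lower bounds are now known, but they cannot simply be plugged into that generator. Its reconstruction reads the variables of the hard polynomial repeatedly and out of order, so it produces only a commutative circuit.

### 1.2 New results

Throughout, $d\ge2$, $\sigma=nsd$, and $\log$ is to base 2.

**Theorem 1.** *Let $\mathbb F$ be a field and let $S\subseteq\mathbb F$ have $nd+1$ elements. There is a set $\mathcal H$ of $n$-tuples of $(d+1)\times(d+1)$ matrices over $\mathbb F$, of size*
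$$|\mathcal H|\le 2^{O(\log^2\sigma\,\cdot\,\log^3 d\,\cdot\,\log(nd))}\le 2^{O(\log^6\sigma)},$$
*with the following property. If $f\in\mathbb F\langle x_1,\dots,x_n\rangle$ has a circuit of size at most $s$ and has a nonzero monomial of degree at most $d$, then $f(A)\neq0$ for some $A\in\mathcal H$.*

*The set $\mathcal H$ depends only on $n,s,d,S$. It can be listed deterministically with $\sigma^{O(1)}$ field operations per tuple.*

If $\mathbb F$ has at most $nd$ elements, apply the theorem over an extension of degree $O(\log(nd))$. Replacing each element of the extension by its multiplication matrix gives a hitting set over $\mathbb F$ itself.

**Corollary 2.** *The following problems are solvable in deterministic quasipolynomial time on a Turing machine.*

1. *Given a noncommutative circuit of polynomial formal degree over $\mathbb Q$ or a fixed finite field, decide whether it computes zero. If it does not, find a monomial with nonzero coefficient. (In the formal degree, every leaf counts as degree one.)*
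2. *Given two context-free grammars in Chomsky normal form and $d$ in unary, decide whether every word of length at most $d$ has the same number of parse trees in both. For unambiguous grammars, this decides whether the languages agree up to length $d$.*

### 1.3 The lower bound we use

For $q\ge2$ and even $k=2h$, the *copy polynomial* is
$$W_{q,k}=\sum_{a_1,\dots,a_h\in[q]}y_{a_1}\cdots y_{a_h}\,y_{a_1}\cdots y_{a_h}.$$

**Theorem A** (Raz [Raz26, §5]). *Over every field, for every $q\ge2$ and even $k$, every noncommutative circuit for $W_{q,k}$ has $q^{\Omega(k)}$ gates.*

The proof rests on OpenAI's Euclidean pricing theorem. Raz credits Liu and Sra with earlier independent exponential lower bounds. The constants do not depend on the field: Equations (5) and (7) and Lemmas 5.1 and 5.2 of [Raz26] give the bound $q^{k/6}/k^{12}$.

We use only the following consequence, for which $k=800$ suffices.

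> **(H)** There is an even constant $k=2h$ such that, over every field and for every $q\ge2$, circuits for $W_{q,k}$ have at least $q^4$ gates.

We fix this $k$ for the rest of the paper. Everything other than (H) is proved below.

### 1.4 Method and credits

Arvind, Joglekar and Srinivasan [AJS09] define the Hadamard product $f\circ g=\sum_w f_wg_w\,w$, where $f_w$ is the coefficient of the word $w$ in $f$. They show that $f\circ g$ has a small circuit when $f$ has a small circuit and $g$ has a small ABP. Their identity tests are white-box tests for ABPs. Arvind and Srinivasan [AS18] later used the product to prove hardness of the noncommutative determinant.

We use the product as the reconstruction step of a generator. An ABP of width $q$ can hold one symbol of $[q]$ fixed along each of $k$ intervals of a word. The Hadamard product with this ABP multiplies the circuit size by $q^3\cdot\mathrm{poly}(d)$, whatever $k$ is. The hardness of $W_{q,k}$, in contrast, is $q^{\Omega(k)}$.

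The main new step is Theorem 6. Arrange the scalars fed to a small circuit as the rows of a matrix, in reading order. Then the circuit cannot vanish on all matrices of polylogarithmic rank, unless it vanishes on all matrices. Applying this about $\log d$ times gives the hitting set.

Low-rank matrices were used as a generator, also recursively, by Andrews and Forbes [AF22] for commutative circuits. Their reduction does not preserve the order of the variables, and the argument in Section 5 supplies that property. Sharing one seed across each level of a binary tree follows Nisan [Nis92] and [FS13].

## 2. Row forms

Fix $f$ as in Theorem 1, and fix $e\le d$ such that $f$ has a nonzero monomial of degree $e$. Assume $e\ge1$; the case $e=0$ is immediate in Section 6. Let $K$ be the algebraic closure of $\mathbb F$.

For $w\in[n]^e$, let $f_w$ be the coefficient of $x_{w_1}\cdots x_{w_e}$ in $f$. Define the commutative polynomial
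$$G(t_1,\dots,t_e)=\sum_{w\in[n]^e}f_w\,t_1^{w_1}\cdots t_e^{w_e}.$$
Distinct words give distinct monomials, so $G\ne0$. Its total degree is at most $\Delta:=nd$.

**Definition.** Let $V$ be a finite-dimensional $K$-vector space and let $m\ge1$. A *row form* with $m$ rows in $V$ is a polynomial function on $V^m$ of the form
$$P(v_1,\dots,v_m)=G\big(\varphi_1(v_{\rho(1)}),\dots,\varphi_e(v_{\rho(e)})\big),\tag{1}$$
where $\rho:[e]\to[m]$ is **nondecreasing** and each $\varphi_p:V\to K$ is affine.

Every row form has degree at most $\Delta$. A row may be used at many positions, but those positions form an interval.

**Lemma 3.** *Let $P$ be a row form with $m$ rows in $V$. Let $\pi:[m]\to[m']$ be nondecreasing, and let $\psi_1,\dots,\psi_m:V'\to V$ be affine maps. Then*
$$P\big(\psi_1(v'_{\pi(1)}),\dots,\psi_m(v'_{\pi(m)})\big)$$
*is a row form with $m'$ rows in $V'$.*

*Proof.* In (1), replace $\rho$ by $\pi\circ\rho$ and $\varphi_p$ by $\varphi_p\circ\psi_{\rho(p)}$. ∎

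In particular, we may restrict rows to a subspace, translate them, merge adjacent rows, or add unused rows.

We may also fix some rows to constants and delete them, provided at least one row is kept. To do so, take $\psi_i$ constant for the fixed rows, and let $\pi(i)$ be the number of kept rows among $1,\dots,i$, or $1$ if there are none.

None of these operations changes the underlying circuit for $f$.

## 3. The Hadamard product step

**Lemma 4.** *Let $Q$ be a row form with $k$ rows in $V$ that depends on each of its rows. For $j\in[k]$ and $a\in[q]$, let $z_j(a)\in V$ and $\theta_j(a)\in K$ be arbitrary. Then*
$$T=\sum_{a_1,\dots,a_k\in[q]}\Big(\prod_{j=1}^k\theta_j(a_j)\Big)\,Q\big(z_1(a_1),\dots,z_k(a_k)\big)\;y_{a_1}\cdots y_{a_k}$$
*has a noncommutative circuit over $K$ of size $O(sd^3q^3)$.*

*Proof.* Write $Q$ as in (1). Since $Q$ depends on every row, the sets $I_j=\rho^{-1}(j)$ are nonempty consecutive intervals that partition $[e]$. Put $\tau_p(a)=\varphi_p(z_{\rho(p)}(a))\in K$.

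*The branching program.* We build an ABP $B$ in the variables $x_i$, with coefficients in $K\langle y_1,\dots,y_q\rangle$. It has layers $0,\dots,e$. Layer $p$ has nodes $(p,a)$ for $a\in[q]$. If $p=0$ or $p$ is the last element of some $I_j$, these $q$ nodes are identified into one. The source is the node in layer $0$ and the sink is the node in layer $e$.

For each $p\in I_j$ and $a\in[q]$, there is an edge from $(p-1,a)$ to $(p,a)$. The coefficient of $x_i$ on this edge is
$$\begin{cases}\tau_p(a)^i\,\theta_j(a)\,y_a&\text{if $p$ is the first element of $I_j$,}\\ \tau_p(a)^i&\text{otherwise.}\end{cases}$$

A source-to-sink path chooses one symbol $a_j$ for each interval $I_j$. So the coefficient in $B$ of a word $w\in[n]^e$ is
$$B_w=\sum_{a_1,\dots,a_k}\Big(\prod_{j=1}^k\theta_j(a_j)\Big)\Big(\prod_{p=1}^e\tau_p(a_{\rho(p)})^{w_p}\Big)\,y_{a_1}\cdots y_{a_k}.$$
Words of other lengths have coefficient zero. By the definition of $G$,
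$$T=\sum_w f_wB_w .$$
Thus $T$ is the Hadamard product $f\circ B$ evaluated at $x_1=\dots=x_n=1$.

*The circuit.* We apply the product construction of [AJS09, Theorem 5] in matrix form. Let $D\le(d+1)q$ be the number of nodes of $B$. Let $M_i$ be the $D\times D$ matrix of coefficients of $x_i$, with parallel edges added. Then $B_w$ is the (source, sink) entry of the product of the matrices $M_i$ along $w$. Hence $T$ is the (source, sink) entry of $f(M_1,\dots,M_n)$.

Replace each gate of the circuit for $f$ by gates computing the $D^2$ entries of its value. A sum or product costs $O(D^3)$ gates. A leaf costs $O(D^2+dq)$ gates. The total is $O(sd^3q^3)$. ∎

## 4. Vanishing on crossing diagonals

Set
$$b=6\lceil\log\sigma\rceil+C_0,$$
where $C_0$ is an absolute constant chosen at the end of the next proof. Recall that $k=2h$.

**Lemma 5.** *Let $Q(z_1,\dots,z_k)$ be a row form with $k$ rows in $K^b$. Suppose that for every $j\in[h]$ and $l\in[b]$, the form $Q$ vanishes on the hyperplane $z_{j,l}=z_{j+h,l}$. Then $Q=0$.*

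*Proof.* Suppose $Q\neq0$. We construct a circuit for $W_{q,k}$, with $q=2^b$, that is too small.

Let $J=[h]\times[b]$, and put $\delta_{j,l}=z_{j+h,l}-z_{j,l}$ for $(j,l)\in J$. Each $\delta_{j,l}$ divides $Q$. In particular, $Q$ depends on every row. In the coordinates $(z_1,\dots,z_h,\delta)$ we can write
$$Q=\sum_{\alpha\in\mathcal A}Q_\alpha(z_1,\dots,z_h)\,\delta^\alpha,\qquad \emptyset\neq\mathcal A\subseteq\{1,\dots,\Delta\}^J,$$
with every $Q_\alpha\neq0$.

*Step 1: isolate one exponent.* Put $R=|J|\Delta$. We claim there is $\omega\in\{1,\dots,R\}^J$ for which $\langle\omega,\alpha\rangle$ has a unique minimizer in $\mathcal A$. This is the isolation lemma in the form of [KS01], and we include its proof.

Fix an index $u\in J$ and all weights except $\omega_u$. As a function of $\omega_u$, the minimum is concave and piecewise linear, with slopes in $\{1,\dots,\Delta\}$. It therefore has at most $\Delta-1$ breakpoints. Two minimizers can differ in coordinate $u$ only if $\omega_u$ is a breakpoint. So a uniformly random $\omega$ fails with probability at most $|J|(\Delta-1)/R<1$.

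Fix a good $\omega$. Let $\alpha^*$ be its minimizer and put $\mu=\langle\omega,\alpha^*\rangle$. Choose $\xi\in K^J$ with $\kappa:=Q_{\alpha^*}(\xi)\ne0$.

*Step 2: expose the copy pattern.* Identify $[q]$ with $\{0,1\}^b$, and write $a[l]$ for the $l$-th bit of $a$. For $j\in[h]$, define points of $K^b$ depending on a parameter $\varepsilon$ by
$$z_j(a,\varepsilon)_l=\xi_{j,l}+\varepsilon^{\omega_{j,l}}\,a[l],\qquad z_{j+h}(a,\varepsilon)_l=\xi_{j,l}+\varepsilon^{\omega_{j,l}}\,(1-a[l]).$$
For $\mathbf a=(a_1,\dots,a_k)\in[q]^k$, let
$$g_{\mathbf a}(\varepsilon)=Q\big(z_1(a_1,\varepsilon),\dots,z_k(a_k,\varepsilon)\big).$$

Under this substitution, $\delta_{j,l}=\varepsilon^{\omega_{j,l}}(1-a_j[l]-a_{j+h}[l])$. Since all weights are positive, $Q_\alpha$ becomes $Q_\alpha(\xi)$ plus a multiple of $\varepsilon$. By the uniqueness of $\alpha^*$, the coefficient of $\varepsilon^\mu$ in $g_{\mathbf a}$ is
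$$\kappa\prod_{(j,l)\in J}\big(1-a_j[l]-a_{j+h}[l]\big)^{\alpha^*_{j,l}}.\tag{2}$$

Every exponent in (2) is positive. So (2) is zero unless $a_j=a_{j+h}$ for all $j\in[h]$. In that case it equals $\kappa\prod_{j\le h}\theta_j(a_j)$, where
$$\theta_j(a)=\prod_{l=1}^b(1-2a[l])^{\alpha^*_{j,l}}\in\{1,-1\}.$$
Set $\theta_j\equiv1$ for $j>h$. Since $\theta_j(a)^2=1$,
$$\kappa\,W_{q,k}=\sum_{\mathbf a}\Big(\prod_{j=1}^k\theta_j(a_j)\Big)\big([\varepsilon^\mu]\,g_{\mathbf a}\big)\;y_{a_1}\cdots y_{a_k}.\tag{3}$$

*Step 3: interpolate.* Each $g_{\mathbf a}$ has degree at most $E=\Delta R=hb\Delta^2$. Choose distinct $\varepsilon_0,\dots,\varepsilon_E\in K$. There are scalars $\lambda_0,\dots,\lambda_E$ such that $[\varepsilon^\mu]g=\sum_i\lambda_i\,g(\varepsilon_i)$ for every polynomial $g$ of degree at most $E$.

So (3) expresses $W_{q,k}$ as a linear combination of $E+1$ polynomials of the kind in Lemma 4. Hence $W_{q,k}$ has a circuit over $K$ of size
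$$O(b\Delta^2\cdot sd^3q^3)\le C_1\,b\,\sigma^5q^3,$$
where $C_1$ is an absolute constant that does not depend on $C_0$.

By (H), it follows that $2^b=q\le C_1b\,\sigma^5$. But $2^b\ge2^{C_0}\sigma^6$ and $b\le(12+C_0)\sigma$. Choosing $C_0$ with $2^{C_0}>C_1(12+C_0)$ gives a contradiction. ∎

## 5. Nonzero row forms are nonzero at points of low rank

For a nonzero row form $P$, define
$$\operatorname{rk}(P)=\min\{\dim\operatorname{span}(v_1,\dots,v_m)\;:\;P(v_1,\dots,v_m)\neq0\}.$$
Let $\nu(m)$ be the maximum of $\operatorname{rk}(P)$ over all nonzero row forms with at most $m$ rows, in all spaces $V$. Clearly $\nu(m)\le m$.

**Theorem 6.** *For every $m\ge1$, we have $\nu(m)\le k+kb\,\lceil 2k\ln m\rceil$.*

*Proof.* Let $m\ge k$ and put $m'=m-\lfloor m/k\rfloor$. We show that
$$\nu(m)<\nu(m')+kb.\tag{4}$$
This suffices. Indeed $m'\le m(1-\frac1{2k})$, so at most $\lceil2k\ln m\rceil$ applications of (4) bring the number of rows below $k$, where $\nu<k$.

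Suppose (4) fails. Then some nonzero row form $P$ with at most $m$ rows has
$$N:=\operatorname{rk}(P)\ge\nu(m')+kb.$$
Adding unused rows does not change $\operatorname{rk}(P)$, so assume that $P$ has exactly $m$ rows. Restrict all rows to the span of a point attaining $\operatorname{rk}(P)$. Then $\dim V=N$, the form $P$ is still nonzero, and
$$P(v_1,\dots,v_m)=0\quad\text{whenever $v_1,\dots,v_m$ do not span $V$.}\tag{5}$$
Split $[m]$ into consecutive blocks $B_1,\dots,B_k$, each with at least $\lfloor m/k\rfloor$ rows.

We first find a point at which $P$ is nonzero and each block uses $b$ directions that no other block uses.

**Claim.** *For each $j=0,\dots,k$ there are a decomposition $V=U\oplus C_1\oplus\dots\oplus C_j$, with $\dim C_1=\dots=\dim C_j=b$, and a point $v$ with $P(v)\ne0$, such that:*

- *$v_i\in U\oplus C_{j'}$ whenever $i\in B_{j'}$ with $j'\le j$;*
- *$v_i\in U$ whenever $i\in B_{j'}$ with $j'>j$.*

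*Proof of the Claim.* For $j=0$, take $U=V$ and any point with $P(v)\neq0$.

Assume the claim for $j-1$. Write $v_i=u_i+c_i$ with $u_i\in U$. Here $c_i\in C_{j'}$ if $i\in B_{j'}$ with $j'<j$, and $c_i=0$ otherwise.

Keep the rows in $B_j$ fixed, and keep all the $c_i$ fixed. Regard the $u_i$ with $i\notin B_j$ as variables ranging over $U$. By Lemma 3, this gives a row form with at most $m'$ rows in $U$. It is nonzero because $P(v)\ne0$.

By the definition of $\nu$, this form is nonzero at some point $(u'_i)_{i\notin B_j}$ whose span has dimension at most
$$\nu(m')\le N-kb\le N-jb=\dim U-b.$$
Choose a subspace $U'\subseteq U$ of dimension $\dim U-b$ that contains all the $u'_i$. Let $C_j$ be a complement of $U'$ in $U$.

Put $v'_i=u'_i+c_i$ for $i\notin B_j$, and $v'_i=v_i$ for $i\in B_j$. Then $P(v')\neq0$. The rows of $B_j$ lie in $U=U'\oplus C_j$. The rows of each earlier block $B_{j'}$ lie in $U'\oplus C_{j'}$. The rows of later blocks lie in $U'$. This proves the Claim.

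Now take $j=k$ in the Claim. Let $\eta_{j,1},\dots,\eta_{j,b}$ be a basis of $C_j$. For $i\in B_j$, write
$$v_i=u_i+\sum_{l=1}^b\gamma_{i,l}\,\eta_{j,l},\qquad u_i\in U,\quad\gamma_{i,l}\in K.$$
We let the vectors $\eta_{j,l}$ and $\eta_{j+h,l}$ move independently along the line through them. For $j\in[h]$ and $l\in[b]$, set
$$\Lambda_{j,l}(z)=\Lambda_{j+h,l}(z)=(1-z)\,\eta_{j,l}+z\,\eta_{j+h,l}\qquad(z\in K).$$
For $j\in[k]$, $i\in B_j$ and $z_j\in K^b$, set
$$v_i(z_j)=u_i+\sum_{l=1}^b\gamma_{i,l}\,\Lambda_{j,l}(z_{j,l}).$$

Let $Q(z_1,\dots,z_k)$ be the value of $P$ at these rows. The blocks are consecutive and the maps $v_i(\cdot)$ are affine. So by Lemma 3, $Q$ is a row form with $k$ rows in $K^b$. It has two properties.

- **$Q\neq0$.** Take $z_j=(0,\dots,0)$ for $j\le h$ and $z_j=(1,\dots,1)$ for $j>h$. Then $v_i(z_j)=v_i$ for every $i$, so $Q$ takes the value $P(v)\neq0$.
- **$Q$ vanishes whenever $z_{j,l}=z_{j+h,l}$ for some $j\in[h]$ and $l\in[b]$.** All rows lie in the span of $U$ and the $kb$ vectors $\Lambda_{j',l'}(z_{j',l'})$. Two of these vectors coincide. So the rows span at most $(N-kb)+(kb-1)<N$ dimensions, and (5) applies.

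Together these contradict Lemma 5. This proves (4). ∎

## 6. The hitting set

Put
$$L=\lceil\log d\rceil,\qquad r=k+kb\lceil2k\ln d\rceil=O(\log\sigma\cdot\log d).$$
These numbers depend only on $n,s,d$.

**Construction.** A *seed* consists of a column vector $v$ of length $r$ and $2L$ matrices $Z_{l,0},Z_{l,1}$ ($l\in[L]$), each of size $r\times r$. For $p\in[d]$, write $p-1=\sum_{l=1}^L\beta_l2^{l-1}$ with $\beta_l\in\{0,1\}$, and set
$$t_p=(1,0,\dots,0)\;Z_{1,\beta_1}Z_{2,\beta_2}\cdots Z_{L,\beta_L}\;v.\tag{6}$$
Let $E_{p,p'}$ denote the matrix units with indices in $\{0,\dots,d\}$. Define
$$A_i=\sum_{p=1}^d t_p^{\,i}\,E_{p-1,p}\qquad(i\in[n]).$$
Let $\mathcal H$ be the set of tuples $(A_1,\dots,A_n)$ obtained from all seeds with entries in $S$.

A seed has $2Lr^2+r=O(\log^2\sigma\cdot\log^3d)$ entries, so
$$|\mathcal H|\le(nd+1)^{2Lr^2+r}.$$
This is the bound in Theorem 1. Each tuple is computed from its seed with $\sigma^{O(1)}$ field operations.

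*Proof of Theorem 1.* If $e=0$, the $(0,0)$ entry of $f(A)$ is the nonzero constant term of $f$, and we are done. For $e\ge1$, only words of length $e$ contribute to the $(0,e)$ entry, and
$$f(A_1,\dots,A_n)_{0,e}=G(t_1,\dots,t_e).\tag{7}$$

We first find a seed over $K$ that makes (7) nonzero. We construct nonzero row forms $P_0,\dots,P_L$, where $P_l$ has $2^{L-l}$ rows in $K^r$.

Let $P_0(v_1,\dots,v_{2^L})$ be $G$ applied to the first coordinates of $v_1,\dots,v_e$. It is nonzero because $G\neq0$.

Suppose $P_{l-1}$ has been constructed, and put $m=2^{L-l}\le d$. Merge rows $2i-1$ and $2i$ for each $i\in[m]$. This presents $P_{l-1}$ as a nonzero row form with $m$ rows in $K^r\oplus K^r$.

By Theorem 6, this form is nonzero at a point whose rows lie in a subspace of dimension at most $r$. That subspace is the image of a linear map $v\mapsto(Z_{l,0}v,\,Z_{l,1}v)$ on $K^r$, for some matrices $Z_{l,0},Z_{l,1}$ over $K$. Therefore
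$$P_l(v_1,\dots,v_m):=P_{l-1}\big(Z_{l,0}v_1,\,Z_{l,1}v_1,\;\dots,\;Z_{l,0}v_m,\,Z_{l,1}v_m\big)$$
is nonzero. It is a row form by Lemma 3.

Finally, choose $v\in K^r$ with $P_L(v)\neq0$. Unwinding the definitions gives $P_L(v)=G(t_1,\dots,t_e)$, with $t_p$ as in (6).

Thus (7) is a nonzero polynomial in the entries of the seed, and its coefficients lie in $\mathbb F$. Each $t_p$ has degree at most one in each entry, and $\deg G\le nd$. So (7) has degree at most $nd<|S|$ in each entry. It is therefore nonzero at some seed with entries in $S$. ∎

## 7. Proof of Corollary 2

**Part 1.** Let $d$ bound the formal degree, and evaluate the circuit on every tuple of $\mathcal H$.

Over a fixed finite field, an extension with more than $nd$ elements can be found by exhaustive search in polynomial time.

Over $\mathbb Q$, take $S=\{0,\dots,nd\}$, so that the entries of each $A_i$ have polynomial bit length. Number the gates in topological order. Let $\Gamma\ge1$ bound the operator norms of the values at the leaves. By induction, if gate $j$ has formal degree $d_j$, its value has norm at most $(2^j\Gamma)^{d_j}$. Its denominators divide the $d_j$-th power of the product of the denominators of the circuit's constants. So each evaluation takes polynomial time.

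If $f\ne0$, the entries (7) identify a degree $e$ in which $f$ has a nonzero monomial. For a word $u$ of length at most $e$, consider the Hadamard product
$$f\circ\big(u\,(x_1+\dots+x_n)^{e-|u|}\big).$$
It is nonzero exactly when $f$ has a monomial of degree $e$ with prefix $u$. The second factor has an ABP of width one, so the product has a circuit of polynomial size and formal degree, by the gate-by-gate construction in Lemma 4. Extending $u$ one letter at a time finds a monomial after at most $nd$ further tests.

**Part 2.** Check the empty word directly. For a nonterminal $X$ and $1\le l\le d$, define
$$X_1=\sum_{X\to x_i}x_i,\qquad X_l=\sum_{X\to YZ}\;\sum_{j=1}^{l-1}Y_j\,Z_{l-j}\quad(l\ge2).$$
The coefficient in $X_l$ of a word of length $l$ is its number of parse trees from $X$. These equations form a circuit over $\mathbb Q$ of polynomial size and formal degree. Apply Part 1 to $\sum_{l\le d}(X_l-X'_l)$, where $X$ and $X'$ are the two start symbols. ∎

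## 8. What remains open

The test runs in quasipolynomial time, and a polynomial-time deterministic test remains open. The theorem also requires a degree bound, so it does not give an efficient test for circuits whose monomials all have exponential degree.
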